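\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathsf N}
\newcommand{\K}{\mathsf K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\Fall}{\mathscr F_{m,\alpha}}
\newcommand{\Famp}{\mathscr F^{\rm AMP}_{m,\alpha}}
\newcommand{\Fst}{\mathscr F^{\rm st}_{m,\alpha}}
\newcommand{\Cset}{\mathscr C_{m,\alpha}}
\newcommand{\Val}{\mathscr V^{\rm AMP}}
\newcommand{\dBL}{d_{\rm BL}}
\newcommand{\op}{{\rm op}}
\newcommand{\de}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
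\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\cl}{cl}

\title{How far from Gaussian can a stable algorithm\\ project a Gaussian point cloud?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take $n$ independent standard Gaussian points in $\R^d$, with $n/d\to\alpha\in(0,\infty)$, and project them on a data-dependent subspace of fixed dimension $m$. Montanari and Zhou described the empirical distributions that a two-stage approximate message passing (AMP) algorithm can produce in this way, and conjectured that this algorithm is optimal.

We prove a converse to their inner bound for every $m$ and $\alpha$. If the output of an algorithm changes by $o(1)$ when one random data point is resampled, then every distribution it realizes is a limit of two-stage AMP distributions. This covers Lipschitz algorithms and all polynomials of degree $o(n)$. The degree scale $n$ is sharp, since degree $\omega(n)$ suffices to realize every feasible distribution. We also prove a Parisi-type formula for the optimal value, for every $m$ and every bounded continuous objective, without assuming that a minimizer exists.
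\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\in\R^{n\times d}$ have independent rows $x_1,\dots,x_n\sim\N(0,I_d)$. Throughout, $n,d\to\infty$ with $n/d\to\alpha\in(0,\infty)$, while $m\ge1$ stays fixed. A matrix $W\in\R^{d\times m}$ determines the empirical distribution
\[
\widehat P(X,W)=\frac1n\sum_{i=1}^n\delta_{W^\top x_i}.
\]
The feasible set $\Fall$ consists of all limits in probability of $\widehat P(X,W)$, where $W=W_n(X,\omega)$ has orthonormal columns and $\omega$ is an independent seed.

This set is the null model for projection pursuit. Diaconis and Freedman \cite{DF84} showed that only the Gaussian law survives when $n/d\to\infty$. Non-Gaussian limits appear at finite $\alpha$, and bounds on $\Fall$ were given in \cite{BKN18,MZ22}. The dual problem is to maximize the perceptron Hamiltonian $n^{-1}\sum_ih(W^\top x_i)$.

Montanari and Zhou \cite{MZ24} asked which feasible laws can be found efficiently. Their main theorem is an inner bound: a two-stage AMP algorithm realizes an explicit set $\Famp$ of laws of stochastic integrals. They conjectured that the corresponding value
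\[
\Val_{m,\alpha}(h)=\sup_{P\in\Famp}\int h\,\de P
\]
is optimal among polynomial-time algorithms. For $m=1$ and $h\in C^2$ they also obtained a Parisi-type formula for the value at a given size of the first stage, provided that the infimum in this formula is attained. Their approach is extended to multi-index models in \cite{MZ26}.

The closest later work is by Huang, Sellke and Sun \cite{HSS26}. For $m=1$, they characterized the laws realized by algorithms with Lipschitz constant $O(n^{-1/2})$, in our normalization, through a different control problem. They conjectured that their algorithms and those of \cite{MZ24} have the same power.

We prove the following for all $m$ and $\alpha$.
\begin{enumerate}
\item The closure of $\Famp$ is exactly the set of laws realized by algorithms that are stable under resampling one data point (Theorem \ref{thm:main}). No rate of stability and no overlap concentration is assumed. For $m=1$ this proves the conjecture of \cite{HSS26}, with sets of laws compared up to weak closure.
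\item Polynomials of degree $D$ realize exactly the closure of $\Famp$ when $1\ll D\ll n$, and exactly $\Fall$ when $D\gg n$ (Theorem \ref{thm:degree}).
\item The value $\Val_{m,\alpha}(h)$ is given by a Parisi-type formula for every bounded continuous $h$ (Theorem \ref{thm:parisi}). For $m=1$ it is the infimum of the Parisi functional over non-negative order parameters.
\end{enumerate}
Optimality among \emph{all} polynomial-time algorithms remains a conjecture. We also do not treat the Ising constraint, which is covered by \cite{HSS26}.

Section \ref{sec:results} states the results. Section \ref{sec:hard} proves hardness, Sections \ref{sec:amp} and \ref{sec:two} identify the resulting outer bound with the two-stage set, and Section \ref{sec:parisi} proves the Parisi formula. Theorem \ref{thm:degree} is proved in the appendix.

\subsection*{Related work}

Sharp Lipschitz thresholds originate in the branching overlap gap property of Huang and Sellke \cite{HS21,HS23}. From it we take the idea of following the output along increasingly correlated instances. That method needs overlaps to concentrate, which can fail for stable algorithms. We enforce concentration by a change of measure of entropy $o(n)$, chosen so that Gaussian side information no longer helps. This step is related to pinning lemmas \cite{Mon08,Eld20}. Events of probability $e^{-o(n)}$ were used to reach degree $o(n)$ in \cite{HS25}.

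The splitting of an optimal algorithm into a fixed-point stage and an incremental stage appears in \cite{Sel21,HS23}, and our parameter $p$ in Section \ref{sec:two} is modeled on the correlation parameter of \cite{HS23,HSS26}. Non-monotone order parameters were introduced in \cite{AMS21}. Comparisons of AMP with low-degree polynomials began in the setting of estimation \cite{MW22}; see \cite{Li26,FJSW26} for growing degree. For $m=1$, the free energy of the spherical perceptron was recently determined \cite{Ope26,CM26}. We do not use that result.

\subsection*{Notations}

We write $|\cdot|$ and $\ip\cdot\cdot$ for Euclidean and Frobenius norms and inner products, $\|\cdot\|_\nu$ and $\ip\cdot\cdot_\nu$ for those of $L^2(\nu)$, and $\preceq$ for the semidefinite order. Monotonicity of matrix functions refers to this order. The Jacobian of $f$ is $J_f$. Weak convergence is metrized by $\dBL$, the supremum over $1$-Lipschitz test functions bounded by $1$, and $\cl$ denotes weak closure. The matrix $X^{(i)}$ is $X$ with row $i$ replaced by a fresh $\N(0,I_d)$ vector. Constants $C,c$ may depend on $m,\alpha$. We use freely that a $k\times d$ standard Gaussian matrix has operator norm at most $\sqrt k+\sqrt d+t$ with probability at least $1-e^{-t^2/2}$.

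\section{Main results}\label{sec:results}

\subsection{Stable algorithms}

An \emph{algorithm} is a sequence of measurable maps $W=W_n(X,\omega)\in\R^{d\times m}$, with no restriction on running time. It \emph{realizes} $P$ if $W^\top W\to I_m$ and $\widehat P(X,W)\to P$ in probability.

\begin{defn}
An algorithm is \emph{stable} if
\[
\frac1n\sum_{i=1}^n\E\min\big(1,\,|W(X,\omega)-W(X^{(i)},\omega)|^2\big)\to0 .
\]
The set of laws realized by stable algorithms is denoted by $\Fst$.
\end{defn}

This is a replace-one stability condition of the kind used in learning theory \cite{BE02}. It covers two standard classes.
\begin{itemize}
\item If $X\mapsto W$ is $L_n$-Lipschitz, the Gaussian Poincar\'e inequality gives $\sum_i\E|W(X)-W(X^{(i)})|^2\le2dmL_n^2$. So $L_n=o(1)$ suffices.
\item If $W$ is a polynomial in $X$ of degree $D$, or any sum of functions of at most $D$ rows each, the Efron--Stein decomposition bounds the same sum by $2D\,\E|W|^2$. So $D=o(n)$ and $\E|W|^2=O(1)$ suffice.
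\end{itemize}

\subsection{The set of distributions realized by stable algorithms}

We first recall the set of \cite[Section 3.2]{MZ24}. Let $V\sim\N(0,Q)$. A differentiable map $F:\R^m\to\R^m$ is a \emph{$Q$-contraction} if $\E F(V)F(V)^\top=\alpha Q$ and $\E J_F(V)^\top SJ_F(V)\preceq\alpha S$ for some $S\succ0$. The set $\Famp$ consists of the laws of
\begin{equation}\label{eq:two}
V+\frac1\alpha F(V)+\int_0^1M(t)(I+\Phi_t)\,\de B_t .
\end{equation}
Here $F$ is a $Q$-contraction, $B$ is an $m$-dimensional Brownian motion independent of $V$, and $M$ is deterministic with $Q+\int_0^1MM^\top\de t=I$. The control $\Phi$ is progressively measurable for the filtration generated by $V$ and $B$, and $\E\Phi_t\Phi_t^\top\preceq I/\alpha$ for all $t$.

The closure of this set has a simpler description.

\begin{defn}\label{def:system}
A \emph{covariance path} is a non-decreasing map $Q$ from $[0,1]$ to positive semidefinite $m\times m$ matrices with $Q(1)=I$ and $\Tr Q(t)=mt$. A \emph{system} with path $Q$ consists of a filtration $(\cF_t)$, an adapted process $G$ and an $\cF_1$-measurable $R\in L^2$, both with values in $\R^m$. We require that $G_0=0$ and that $G_t-G_s\sim\N(0,Q(t)-Q(s))$ is independent of $\cF_s$ for $s<t$. The system is \emph{admissible} if
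\begin{equation}\label{eq:adm}
\alpha\,\E RR^\top\preceq I,\qquad\alpha\,\E\Cov(R\mid\cF_t)\preceq I-Q(t)\quad\text{for all }t .
\end{equation}
Let $\Cset$ be the set of laws of $G_1+R$ over all admissible systems.
\end{defn}

The $\sigma$-algebra $\cF_0$ need not be trivial. The condition on the trace is only a normalization: any continuous non-decreasing path from $0$ to $I$ can be reparametrized to satisfy it. In the proof, $G_1$ will be the cavity field of a data point and $R$ the reaction of the algorithm to that point.

\begin{thm}[Tightness of the two-stage inner bound]\label{thm:main}
Let $m\ge1$ and $\alpha\in(0,\infty)$.
\begin{itemize}
\item[$(a)$] \emph{Characterization.} We have $\Fst=\cl\Famp=\Cset$.
\item[$(b)$] \emph{Hardness.} For every $\varepsilon>0$ there is $\delta>0$ such that every stable algorithm satisfies
\[
\P\Big(|W^\top W-I|\le\delta\ \text{ and }\ \dBL\big(\widehat P(X,W),\Cset\big)\ge\varepsilon\Big)\to0 .
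\]
\end{itemize}
\end{thm}

In particular, a stable algorithm with orthonormal output has $n^{-1}\sum_ih(W^\top x_i)\le\Val_{m,\alpha}(h)+o_\P(1)$ for every $h\in C_b(\R^m)$.

\begin{thm}[Degree threshold]\label{thm:degree}
Consider algorithms that are polynomials in $X$ of degree at most $D_n$, with coefficients depending on $\omega$ and with $\E|W|^2=O(1)$. The set of laws they realize equals $\cl\Famp$ if $D_n\to\infty$ and $D_n/n\to0$. It equals $\Fall$ if $D_n/n\to\infty$.
\end{thm}

\subsection{Extended Parisi variational principle}

For $A\succeq0$ put $\mathsf H_Af(x)=\sup_z\{f(x+Az)-\frac12\ip z{Az}\}$. Fix a covariance path $Q$, a grid $0=t_0<\dots<t_L=1$, and matrices $A_0,\dots,A_{L-1}\succeq0$ and $A_L\succ0$. Let $\Delta Q_k=Q(t_k)-Q(t_{k-1})$ and $g_k\sim\N(0,\Delta Q_k)$, and define
\begin{gather*}
f_L=\mathsf H_{A_L}h,\qquad f_{k-1}=\mathsf H_{A_{k-1}}\big(\E f_k(\,\cdot+g_k)\big),\\
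\mathsf P_Q(t,A)=f_0(0)+\frac1{2\alpha}\sum_{k=1}^L\Tr\big[(A_k+\dots+A_L)^{-1}\Delta Q_k\big].
\end{gather*}
For $m=1$, the Parisi functional of \cite{MZ24} is
\[
\mathsf F(\mu,c)=f_\mu(0,0)+\frac1{2\alpha}\int_0^1\frac{\de t}{c+\int_t^1\mu(s)\,\de s},
\]
where $\partial_tf_\mu+\frac12\mu(t)(\partial_xf_\mu)^2+\frac12\partial_x^2f_\mu=0$ and $f_\mu(1,\cdot)=\mathsf H_ch$. For step functions $\mu$, this equation is solved by the Cole--Hopf transform.

\begin{thm}[Unconditional strong duality]\label{thm:parisi}
For every $h\in C_b(\R^m)$,
\[
\Val_{m,\alpha}(h)=\sup_Q\ \inf_{L,\,t,\,A}\mathsf P_Q(t,A).
\]
When $m=1$,
\[
\Val_{1,\alpha}(h)=\inf\big\{\mathsf F(\mu,c):\ c>0,\ \mu\ge0\text{ a step function}\big\}.
\]
\end{thm}

The last formula is the replica prediction of \cite{MZ24} for the global maximum, with the monotonicity constraint on $\mu$ removed. Signed order parameters and the outer optimization over the first stage, both present in \cite[Section 3.4]{MZ24}, are not needed.

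\subsection{A compactness lemma}

Definition \ref{def:system} also makes sense on a finite grid of times containing $0$ and $1$, with $Q$ interpolated linearly. Call a system \emph{$\varepsilon$-admissible} if \eqref{eq:adm} holds at its times with $\varepsilon I$ added to the right-hand sides.

\begin{lem}\label{lem:compact}
Consider $\varepsilon_j$-admissible systems with $\varepsilon_j\to0$, defined on $[0,1]$ or on grids of vanishing mesh. Along a subsequence, the paths converge to some $Q$, and $(G_1,R)$ converges in law to the terminal pair of an admissible system with path $Q$. In particular, $\Cset$ is compact.
\end{lem}

\begin{proof}
The paths are uniformly Lipschitz, so a subsequence converges. For rational $t$, record $G$ and $\E[R\mid\cF]$ at the last available time not exceeding $t$. These variables are bounded in $L^2$. Pass to a joint limit $(G_t,R_t)_{t\in\mathbb Q\cap[0,1]}$, set $R=R_1$, and extend $G$ by $L^2$ continuity. Let $\cF_t$ be generated by the variables with index at most $t$. Independence of increments passes to the limit. Fatou's lemma gives $\alpha\E RR^\top\preceq I$ and $\alpha\E(R-R_t)(R-R_t)^\top\preceq I-Q(t)$. This implies \eqref{eq:adm} for rational $t$, and then for all $t$ by approximation from below.
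\end{proof}

\section{Hardness for stable algorithms: Proof of Theorem \ref{thm:main}$(b)$}\label{sec:hard}

The theorem reduces to the following statement, in which $n$ may run along a subsequence.

\begin{prop}\label{prop:hard}
Let $W$ be deterministic and stable, with $\|W\|_\op\le1$. Given a law $P$, put
\[
\theta(X)=\dBL(\widehat P(X,W),P)+|W^\top W-I| .
\]
If $\liminf_n\P(\theta<r)>0$ for every $r>0$, then $P\in\Cset$.
\end{prop}

To deduce Theorem \ref{thm:main}$(b)$, replace each singular value $s$ of $W$ by $\min(\sqrt2s,1)$. This map is Lipschitz in Frobenius norm, so it preserves stability. When $|W^\top W-I|\le\delta\le1/2$, it makes $W$ orthonormal and moves $\widehat P$ by at most $\delta\|X\|_\op/\sqrt n$.

Suppose that $(b)$ fails for a sufficiently small $\delta$. Along a subsequence, with probability bounded below, the new $W$ is orthonormal and $\widehat P$ lies in the compact set of laws with second moment at most $C$ and distance at least $\varepsilon/2$ from $\Cset$. By Markov's inequality we can fix the seeds so that this property and stability both persist. The distributions of $\widehat P$, restricted to this event, have a nonzero subsequential limit. Any $P$ in its support satisfies the hypothesis of Proposition \ref{prop:hard}, a contradiction.

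The rest of the section proves the proposition.

\subsection{A change of measure}

Let $\gamma$ be the law of $X$. Let $\mathcal N$ be the set of probability measures $\nu=\varphi^2\gamma$ with $\varphi$ bounded above and away from zero, with bounds allowed to depend on $\nu$. Define a symmetric measure $J_\nu$ on pairs of matrices by
\[
\int U\,\de J_\nu=\sum_i\E_\gamma\big[\varphi(X)\varphi(X^{(i)})\,U(X,X^{(i)})\big].
\]
For a function $u$ and a pair $(X,X')$, write $\nabla u=u(X')-u(X)$ and $\bar u=(u(X)+u(X'))/2$. Put
\[
\cE_\nu(u)=\frac12\int|\nabla u|^2\de J_\nu,\qquad
\cI(\nu)=\sum_i\E_\gamma\big(\varphi(X)-\varphi(X^{(i)})\big)^2=2n-2\int\de J_\nu .
\]
The \emph{$\nu$-chain} is the Markov process that jumps from $X$ to $X^{(i)}$ with intensity $r_i=\varphi(X^{(i)})/\varphi(X)$ relative to the Gaussian law of the new row. It is reversible for $\nu$. Its generator $-H$ is bounded, and $\cE_\nu(u)=\ip u{Hu}_\nu$. We write $T_s=e^{-sH}$ and
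\[
\Gamma(f,g)(X)=\sum_i\E\big[r_i\,(\nabla f\,\nabla g^\top)(X,X^{(i)})\bigm|X\big].
\]

Let $\mathcal W$ be the finite set of functions $Wa$, where $a=e_j$ or $a=(e_j+e_l)/\sqrt2$ with $j<l$. Each $w\in\mathcal W$ satisfies $|w|\le1$. For $\tau>0$ define
\[
\K^w_\nu(\tau)=\min_f\big\{\|w-f\|_\nu^2+\tau\cE_\nu(f)\big\}=\Big\langle w,\frac{\tau H}{1+\tau H}w\Big\rangle_\nu .
\]
The minimizer is $f_\tau=(1+\tau H)^{-1}w$. The function $\K^w_\nu$ is non-decreasing, $1$-Lipschitz in $\log\tau$, and at most $\min(1,\tau\cE_\nu(w))$. With $\psi(k)=3k-k^2$, consider
\begin{gather*}
\mathcal U(\nu)=\sqrt n\sum_{w\in\mathcal W}\int_0^\infty\psi\big(\K_\nu^w(\tau)\big)\frac{\de\tau}{\tau^{3/2}},\\
\mathcal J(\nu)=\cI(\nu)+\KL(\nu\|\gamma)+n\,\E_\nu\theta+\mathcal U(\nu).
\end{gather*}

\begin{lem}
We have $\inf_{\mathcal N}\mathcal J=o(n)$.
\end{lem}

\begin{proof}
The function $\theta$ is bounded, and
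\[
|\theta(X)-\theta(X^{(i)})|\le2/n+(2+\|X\|_\op/\sqrt n)\,|W(X)-W(X^{(i)})|.
\]
Hence $\cE_\gamma(\theta)=o(n)$. Fix $r>0$ and take $\varphi$ proportional to $n^{-1}+\min(1,(2-\theta/r)_+)$. The hypothesis on $\theta$ gives $\varphi\le C_r$ for large $n$. Therefore $\KL(\nu\|\gamma)=O(1)$, $\cI(\nu)=o(n)$ and $\E_\nu\theta\le2r+o(1)$. Also $\mathcal U(\nu)\le C\sum_w\sqrt{n\cE_\nu(w)}=o(n)$. Let $r\to0$.
\end{proof}

From now on we fix $\nu\in\mathcal N$ with $\mathcal J(\nu)\le\inf\mathcal J+1$. Each of the four terms of $\mathcal J(\nu)$ is non-negative, hence $o(n)$.

For every $\sigma>0$, we have $\|w-T_\sigma w\|_\nu^2\le2\K_\nu^w(\sigma)\le\sqrt{n\sigma}\,\mathcal U(\nu)/n$. We can therefore choose $\sigma\to0$ with $n\sigma\to\infty$ slowly, and then $\bar s\to\infty$ slowly, so that
\begin{equation}\label{eq:scales}
\|W-T_\sigma W\|_\nu\to0,\qquad\bar s\,\cI(\nu)=o(n),\qquad\bar s^2=o(n\sigma).
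\end{equation}
Set $\zeta(s)=(\bar s^2/(ns))^{1/8}$, so that $\zeta(\sigma)\to0$.

\subsection{Overlap concentration}

Let $g$ be a vector-valued function with $|g|\le1$. Draw $X\sim\nu$ and observe $y=g(X)+Z$, where $Z$ is an independent standard Gaussian vector. The posterior law $\nu_y$ of $X$ belongs to $\mathcal N$.

The geometric mean of the densities of $\N(a,I)$ and $\N(b,I)$ is $e^{-|a-b|^2/8}$ times the density of $\N((a+b)/2,I)$. Hence, for any family $U_y$ of functions of pairs,
\begin{equation}\label{eq:channel}
\E_y\int U_y\,\de J_{\nu_y}=\int\kappa\;\E_Z\,U_{\bar g+Z}\;\de J_\nu,\qquad\kappa=e^{-|\nabla g|^2/8}.
\end{equation}
Near-minimality of $\nu$ implies that such an observation has little effect.

\begin{lem}\label{lem:side}
Let $s\in[\sigma,\bar s]$ and $\cE_\nu(g)\le4/s$. For every fixed $b>0$ and every $w\in\mathcal W$,
\[
0\le\K^w_\nu(bs)-\E\,\K^w_{\nu_y}(bs)\le C_b\,\zeta(s)^2,\qquad\Var\K^w_{\nu_y}(bs)\le C_b\,\zeta(s)^2 .
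\]
\end{lem}

\begin{proof}
Use $f_\tau$ as a test function for $\nu_y$. By \eqref{eq:channel} and $\kappa\le1$, we get $\E\K^w_{\nu_y}\le\K^w_\nu$. Since $\psi'\ge1$ on $[0,1]$ and $\psi''=-2$,
\[
\eta(\tau):=\sum_w\big[\psi(\K^w_\nu(\tau))-\E\psi(\K^w_{\nu_y}(\tau))\big]\ge\sum_w\big[\K^w_\nu(\tau)-\E\K^w_{\nu_y}(\tau)+\Var\K^w_{\nu_y}(\tau)\big].
\]
Now compare the other terms of $\E\mathcal J(\nu_y)$ and $\mathcal J(\nu)$. By \eqref{eq:channel}, the first increases by $2\int(1-\kappa)\de J_\nu\le\cE_\nu(g)/2$. The second increases by the mutual information of $X$ and $y$, which is at most $1/2$. The third is unchanged. Since $\mathcal J(\nu_y)\ge\mathcal J(\nu)-1$ for every $y$,
\[
\sqrt n\int_0^\infty\eta(\tau)\tau^{-3/2}\de\tau\le2/s+2\le4\bar s/s .
\]
The function $\eta$ is non-negative, bounded by $C$, and $C$-Lipschitz in $\log\tau$. So the left side is at least $c\,\eta(\tau)^2\sqrt{n/\tau}$ for every $\tau$. Take $\tau=bs$.
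\end{proof}

\begin{prop}\label{prop:overlap}
Let $w\in\mathcal W$ and $u_s=T_sw$. Uniformly over $\sigma\le s_1<s_2\le\bar s$ and $s\in[\sigma,\bar s]$,
\[
(i)\quad\E_\nu\big|T_{s_2-s_1}(u_{s_1}u_{s_1}^\top)-u_{s_2}u_{s_2}^\top\big|\to0,\qquad\qquad(ii)\quad\Var_\nu|u_s|^2\to0 .
\]
\end{prop}

\begin{proof}
We use $|u_s|\le1$ and $\cE_\nu(u_s)\le1/s$. We also use that the functions $x\mapsto(1+bx)^{-1}$, $b>0$, span a dense subspace of both $L^2(0,\infty)$ and $C_0[0,\infty)$. This follows from injectivity of the Stieltjes transform.

\medskip\noindent\textbf{Proof of $(i)$.}
Take $g=u_s$, $\tau=bs$ and $f=f_\tau$. For $A\in L^2(\nu;\R^{d\times d})$, put $\|A\|_\tau^2=\|A\|_\nu^2+\tau\cE_\nu(A)$. We use $f+Ay$ as a test function for $\nu_y$. Since $w-f=\tau Hf$,
\[
2\ip{w-f}{Ag}_\nu=\tau\int\ip{\nabla f}{\nabla A\,\bar g+\bar A\,\nabla g}\,\de J_\nu .
\]
Expanding the squares with the help of \eqref{eq:channel} therefore gives
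\begin{align*}
\E\K^w_{\nu_y}(\tau)&\le\K^w_\nu(\tau)-\tau\int(1-\kappa)\Big(\tfrac12|\nabla f|^2+\ip{\nabla f}{\nabla A\,\bar g}\Big)\de J_\nu-\tau\int\ip{\nabla f}{\bar A\,\nabla g}\de J_\nu+2\|A\|_\tau^2\\
&\le\K^w_\nu(\tau)-\tau\ip{\Gamma(f,g)}A_\nu+3\|A\|_\tau^2 .
\end{align*}
In the second line we bounded the bracket below by $-|\nabla A|^2/2$ and used the symmetry of $J_\nu$. Optimizing over $A$ and applying Lemma \ref{lem:side}, we obtain $\|(1+\tau H)^{-1/2}\Gamma(f,g)\|_\nu\le C_b\zeta(s)/s$. Hence, for $t>0$,
\begin{equation}\label{eq:Gamma}
\|T_t\Gamma(f_{bs},u_s)\|_\nu\le C_b\,\frac{\zeta(s)}s\Big(1+\frac st\Big)^{1/2}.
\end{equation}

Differentiating $s\mapsto T_{s_2-s}(u_su_s^\top)$ shows that the matrix in $(i)$ equals
\[
\int_{s_1}^{s_2}T_{s_2-s}\Gamma(u_s,u_s)\,\de s .
\]
Fix $\varepsilon>0$ and write $e^{-x}=\sum_l\beta_l(1+b_lx)^{-1}+e(x)$, with a finite sum and $\int_0^\infty e(x)^2\de x\le\varepsilon^2$. Substitute $u_s=\sum_l\beta_lf_{b_ls}+e(sH)w$ in the first argument of $\Gamma$. By \eqref{eq:Gamma}, the finite sum contributes at most
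\[
C_\varepsilon\int_\sigma^{s_2}\frac{\zeta(s)}s\Big(1+\frac s{s_2-s}\Big)^{1/2}\de s\le C'_\varepsilon\,\zeta(\sigma)\to0 .
\]
For the remainder, use $\E_\nu|\Gamma(u,v)|\le2\sqrt{\cE_\nu(u)\cE_\nu(v)}$. The spectral theorem gives $\int_0^\infty\cE_\nu(e(sH)w)\de s\le\varepsilon^2$ and $\int_0^\infty\cE_\nu(u_s)\de s\le1$. So the remainder contributes at most $2\varepsilon$.

\medskip\noindent\textbf{Proof of $(ii)$.}
Take $g=|u_s|^2$, which has $\cE_\nu(g)\le4/s$. Let $H_y$ and $f^y_\tau$ be the operator and the minimizer associated with $\nu_y$. Strong convexity of the problem defining $\K^w_{\nu_y}$, together with \eqref{eq:channel} and Lemma \ref{lem:side}, gives
\[
\E\|f_{bs}-f^y_{bs}\|_{\nu_y}^2\le\K^w_\nu(bs)-\E\K^w_{\nu_y}(bs)\to0 .
\]
Approximating $e^{-x}$ uniformly, we get $\E\|u_s-e^{-sH_y}w\|^2_{\nu_y}\to0$. Thus $\E[g\mid y]=\|u_s\|_{\nu_y}^2$ differs from $\ip w{e^{-2sH_y}w}_{\nu_y}$ by $o(1)$ in $L^2$.

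The latter is uniformly approximated by fixed linear combinations of the quantities $\ip w{f^y_{bs}}_{\nu_y}=\|w\|_{\nu_y}^2-\K^w_{\nu_y}(bs)$. These have vanishing variance, by Lemma \ref{lem:side} and $\E_\nu\theta\to0$. So $\Var\E[g\mid y]\to0$. Finally, $\Var g=\Cov(g,y)=\Cov(\E[g\mid y],y)\to0$.
\end{proof}

\subsection{Resampling the trajectory of one row}

Let $\mu_t$ be the joint law of the stationary $\nu$-chain at times $0$ and $t$. Let $\pi_t$ be the same law for the $\gamma$-chain, in which rows are refreshed independently at rate one. The density $\rho_t=\de\mu_t/\de\pi_t$ is symmetric. For $z=(X,X')$, let $z^i$ be obtained by replacing row $i$ of $X'$ with a fresh Gaussian vector. Put
\[
\beta(t)=\sum_i\E_{\pi_t}\big(\sqrt{\rho_t(z^i)}-\sqrt{\rho_t(z)}\big)^2 .
\]

\begin{lem}\label{lem:entropy}
For $\ell>0$, we have $\KL(\mu_\ell\|\pi_\ell)\le\KL(\nu\|\gamma)+2\ell\,\cI(\nu)$ and $\int_0^\ell\beta(t)\de t\le4\ell\,\cI(\nu)$.
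\end{lem}

\begin{proof}
On path space, the density of the $\nu$-chain with respect to the $\gamma$-chain is $\varphi(X_0)\varphi(X_t)\exp\int_0^t(n-\lambda(X_s))\de s$, where $\lambda$ is the total jump rate. So $\rho_t$ is bounded above and away from zero, locally uniformly in $t$, and $k(t)=\KL(\mu_t\|\pi_t)$ tends to $\KL(\nu\|\gamma)$ as $t\downarrow0$.

Both generators are bounded, so we may differentiate $k$. With $a_i=\rho_t(z^i)/\rho_t(z)$, and with $r_i$ evaluated at $X'$,
\[
k'(t)=\sum_i\E_{\mu_t}\big[r_i\log a_i-(a_i-1)\big].
\]
The inequality $\log a\le2(\sqrt a-1)$ gives
\[
r\log a-(a-1)\le2(r-1)(\sqrt a-1)-(\sqrt a-1)^2\le2(r-1)^2-\tfrac12(\sqrt a-1)^2 .
\]
Thus $k'\le2\cI(\nu)-\beta/2$. Integrate, and note that $k(\ell)\ge\KL(\nu\|\gamma)$ by data processing.
\end{proof}

Fix an integer $L$. The matrix $Q_n(s)=\E_\nu(T_sW)^\top T_sW$ is non-increasing and Lipschitz in $\log s$, and $Q_n(\sigma)\to I$. Choose $\bar s=s_0>\dots>s_L=\sigma$ so that consecutive values of $\Tr Q_n(s_k)$ differ by at most $m/L$.

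By Lemma \ref{lem:entropy}, each interval $[(1-\vartheta)\ell,\ell]$ contains a point where $\beta\le4\cI(\nu)/\vartheta$. Let $\vartheta\to0$ slowly. Keeping $s_L=\sigma$, we can shorten each gap $\ell_k=s_{k-1}-s_k$ by a factor $1-o(1)$ so that $\beta(\ell_k)=o(n)$. Along a subsequence we then have
\[
s_0\to\infty,\qquad Q_n(s_k)\to Q_k,\qquad Q_0\preceq\dots\preceq Q_L=I,\qquad\Tr(Q_k-Q_{k-1})\le m/L .
\]

Let $\mu$ be the law of the stationary $\nu$-chain $(X^0,\dots,X^L)$, sampled with gaps $\ell_1,\dots,\ell_L$. Let $\pi$ be the same law for the $\gamma$-chain, and $\varrho=\de\mu/\de\pi$. Under $\pi$, the row trajectories $\xi_i=(x_i^0,\dots,x_i^L)$ are i.i.d. For the rest of this section, $i$ is an independent uniform index and $x_i=x_i^L$. A superscript $(i)$ means that $\xi_i$ is replaced by a fresh trajectory of the $\gamma$-chain.

\begin{lem}\label{lem:cavity}
We have $\KL(\mu\|\pi)=o(n)$ and $\E_\pi|\varrho-\varrho^{(i)}|\to0$.
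\end{lem}

\begin{proof}
By the Markov property,
\[
\varrho=\varphi^2(X^0)\prod_{k=1}^L\frac{\rho_{\ell_k}(X^{k-1},X^k)}{\varphi^2(X^{k-1})}.
\]
Lemma \ref{lem:entropy} and \eqref{eq:scales} give $\KL(\mu\|\pi)\le\KL(\nu\|\gamma)+2\bar s\,\cI(\nu)=o(n)$.

Let $(a,a')$ be the $i$-th rows of $(X^{k-1},X^k)$, and $(b,b')$ their replacements. Pass from one pair to the other through $(a,b')$. The vector $b'$ is fresh relative to $(a,a')$, and $a$ is fresh relative to $(b,b')$. By symmetry of $\rho_{\ell_k}$,
\[
\E_\pi\Big(\sqrt{\rho_{\ell_k}}-\sqrt{\rho_{\ell_k}^{(i)}}\Big)^2\le4\beta(\ell_k)/n\to0 .
\]
The corresponding quantity for $\varphi^2(X^k)$ equals $\cI(\nu)/n\to0$. Each factor $U$ in the numerator or denominator of $\varrho$ is the density of a marginal of $\mu$, so $\E_\mu|U^{(i)}/U-1|=\E_\pi|U^{(i)}-U|\to0$. Hence $\varrho^{(i)}/\varrho\to1$ in $\mu$-probability, and $\E_\pi|\varrho-\varrho^{(i)}|=2\E_\mu(1-\varrho^{(i)}/\varrho)_+\to0$.
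\end{proof}

Let $\tilde\mu$ be the \emph{cavity measure}, obtained by using the density $\varrho^{(i)}$ in place of $\varrho$. It is within $o(1)$ of $\mu$ in total variation. Under $\tilde\mu$, the resampled array has law $\mu$ and is independent of $(i,\xi_i)$, and $\xi_i$ has the same law as under $\pi$.

\subsection{A bound on the reaction term}

The next lemma is the source of the constant $\alpha$ in \eqref{eq:adm}.

\begin{lem}\label{lem:bessel}
Let $u$ be an $\R^d$-valued function of $(\xi_1,\dots,\xi_n)$ with $|u|\le C$ and $\E_\mu|u-u^{(i)}|^2\to0$. Then $\ip{x_i}{u-u^{(i)}}$ is tight under $\mu$, and every subsequential limit $Y$ satisfies $\alpha\,\E Y^2\le\limsup\E_\mu|u|^2$.
\end{lem}

\begin{proof}
Since $\KL(\mu\|\pi)=o(n)$, there is $M_n=e^{o(n)}$ with $\mu(\varrho>M_n)\to0$. Put $v=\sqrt{\min(\varrho,M_n)}\,u$. Lemma \ref{lem:cavity} gives $\E_\pi|v-v^{(i)}|^2\to0$.

Let $v=\sum_{S\subseteq[n]}v_S$ be the Efron--Stein decomposition under $\pi$. Thus $v_S$ depends only on $(\xi_j)_{j\in S}$, has mean zero in each of these variables, and satisfies $|v_S|^2\le C4^{|S|}M_n$. We have $\sum_S|S|\,\|v_S\|_\pi^2=o(n)$. So there is $k=o(n)$ with $\sum_{|S|>k}\|v_S\|_\pi^2\to0$.

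Let $\E_j$ integrate out $\xi_j$, so that $v-\E_jv=\sum_{S\ni j}v_S$. Two distinct sets containing $j$ differ at some index other than $j$. Hence the variables $\ip{x_j}{v_S}$, $S\ni j$, are orthogonal. Writing $X_S$ for the matrix with rows $(x_j)_{j\in S}$, we get
\[
\sum_j\E_\pi\ip{x_j}{v-\E_jv}^2=\sum_S\E_\pi|X_Sv_S|^2\le\sum_S\E_\pi\|X_S\|_\op^2|v_S|^2 .
\]
Fix $\varepsilon>0$. For $|S|\le k$, the event $\|X_S\|_\op^2>(1+\varepsilon)d$ contributes at most $e^{-c_\varepsilon n}$ to $\E\|X_S\|^2_\op$, while $\sum_{|S|\le k}4^{|S|}M_n=e^{o(n)}$. For $|S|>k$, the event $\|X_S\|_\op^2>C_1n$ contributes at most $6^{-n}$ if $C_1$ is large, while $\sum_S4^{|S|}=5^n$. It follows that
\[
\E_\pi\ip{x_i}{v-\E_iv}^2\le\alpha^{-1}\E_\mu|u|^2+o(1).
\]

The left side equals $\E_\mu\tilde Y^2$, where $\tilde Y=\ip{x_i}{v-\E_iv}/\sqrt\varrho$. By Fatou's lemma, it suffices to show that $\tilde Y-\ip{x_i}{u-u^{(i)}}\to0$ in $\mu$-probability. With probability tending to one, both $\varrho$ and $\varrho^{(i)}$ are at most $M_n$, and then this difference is
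\[
\frac{\ip{x_i}{v^{(i)}-\E_iv}}{\sqrt\varrho}+\Big(1-\sqrt{\varrho^{(i)}/\varrho}\Big)\ip{x_i}{u^{(i)}} .
\]
The first term has second moment $\E_\pi|v^{(i)}-\E_iv|^2\to0$ under $\mu$. In the second, the first factor tends to zero in probability. The other factor is tight under $\tilde\mu$, hence under $\mu$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hard}}

Under $\mu$, the matrices $W_k=(T_{s_k}W)(X^k)$ form a martingale. Write $\Delta_k=W_k-W_{k-1}$ for $k\ge1$. By Proposition \ref{prop:overlap}$(i)$, the covariance of each column of $\Delta_k$ given the past tends to zero in Frobenius norm. Consequently $W_{k-1}^\top\Delta_k\to0$. Likewise $\Delta_k^\top\Delta_k'\to0$, where $\Delta'_k$ is a conditionally independent copy of $\Delta_k$. Part $(ii)$ and polarization give $W_k^\top W_k\to Q_k$. Hence $\Delta_k^\top\Delta_k\to Q_k-Q_{k-1}$. All these limits hold in probability.

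Each $W_k$ is also stable, since $\cE_\nu(T_{s_k}W)\le m/\sigma=o(n)$:
\[
\E_\mu|W_k-W_k^{(i)}|^2\le2\cE_\nu(T_{s_k}W)/n+C\sqrt{\cI(\nu)/n}\to0 .
\]

Define the cavity fields and reactions
\[
G_k=(W_k^{(i)})^\top x_i,\qquad R_k=(W_k-W_k^{(i)})^\top x_i .
\]
The former are tight under $\tilde\mu$, and the latter are tight by Lemma \ref{lem:bessel}. Pass to a joint limit in law, denoted by the same letters. It is the same under $\mu$ and $\tilde\mu$, and it has four properties.

\emph{The terminal law is $P$.} Before the limit, $G_L+R_L=W_L^\top x_i$. We know that $\E_\nu\theta\to0$ and $\|W-T_\sigma W\|_\nu\to0$. Also $\|X\|_\op\le C\sqrt n$ with high $\nu$-probability, because $\KL(\nu\|\gamma)=o(n)$. So $\Law(G_L+R_L)=P$.

\emph{The increments of $G$ are Gaussian and independent of the past.} Work under $\tilde\mu$, where $x_i$ is a standard Gaussian vector independent of the $W_k^{(i)}$. This gives $G_0\sim\N(0,Q_0)$ in the limit. Let $\mathcal G_k$ be generated by $i$, $\xi_i$ and the resampled matrices up to level $k$. Then $(G_j,R_j)_{j\le k}$ is $\mathcal G_k$-measurable. For $a\in\R^m$, the conditional characteristic function $\chi=\E[e^{\mathrm i\ip a{G_k-G_{k-1}}}\mid\mathcal G_{k-1}]$ satisfies
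\[
\E\chi=\E_\mu e^{-|\Delta_ka|^2/2},\qquad\E|\chi|^2=\E_\mu e^{-|\Delta_ka-\Delta_k'a|^2/2}.
\]
Therefore $\chi\to e^{-\ip a{(Q_k-Q_{k-1})a}/2}$ in $L^2$. (This is the two-replica computation of \cite{DF84}.) In the limit, $G_k-G_{k-1}\sim\N(0,Q_k-Q_{k-1})$ is independent of $(G_j,R_j)_{j<k}$.

\emph{The initial reaction vanishes.} The matrix $W_0-W_0^{(i)}$ tends to zero, and it depends on $\xi_i$ only through $x_i^0$. Under $\tilde\mu$, the pair $(x_i^0,x_i)$ is within $e^{-(s_0-\sigma)}\to0$ of an independent pair in total variation. So $R_0=0$.

\emph{The reactions obey the budget.} Lemma \ref{lem:bessel} with $u=(W_L-W_k)a$, for arbitrary $a\in\R^m$, gives
\[
\alpha\,\E(R_L-R_k)(R_L-R_k)^\top\preceq I-Q_k .
\]

Set $R=R_L$, so that $\alpha\E RR^\top\preceq I-Q_0$. Using independent randomness, split $G_0$ into $L$ i.i.d.\ Gaussian increments. With the natural filtration, we obtain an admissible system on a grid of mesh at most $1/L$, with terminal law $P$. Let $L\to\infty$ and apply Lemma \ref{lem:compact}. \qed

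\section{Message passing: Proof that $\Fst=\Cset$}\label{sec:amp}

Theorem \ref{thm:main}$(b)$ gives $\Fst\subseteq\Cset$. For the converse we put admissible systems in a form that AMP can simulate.

\begin{defn}
Let $\omega,g_1,\dots,g_N$ be i.i.d.\ $\N(0,1)$. A \emph{triangular pair} is a pair $(Ag,\ \alpha^{-1/2}Af)$, where $A\in\R^{m\times N}$ satisfies $AA^\top=I_m$, each $f_j$ is a smooth compactly supported function of $(\omega,g_1,\dots,g_{j-1})$, and $\E ff^\top\preceq I_N$.
\end{defn}

\begin{lem}\label{lem:tri}
The terminal pair $(G_1,R)$ of an admissible system is a limit of triangular pairs in $2$-Wasserstein distance.
\end{lem}

This is an interpolation problem in a nest algebra, cf.\ \cite{KMT93}. We derive it from Parrott's theorem \cite{Par78}, in the following form. Let $\mathcal H_0\subseteq\mathcal H$ and $\mathcal K_0\subseteq\mathcal K$ be closed subspaces of Hilbert spaces, and let $\mathsf p$ be the projection onto $\mathcal K_0$. Suppose that $C':\mathcal H_0\to\mathcal K$ and $C'':\mathcal H\to\mathcal K_0$ are contractions with $\mathsf pC'=C''|_{\mathcal H_0}$. Then some contraction $C:\mathcal H\to\mathcal K$ satisfies $C|_{\mathcal H_0}=C'$ and $\mathsf pC=C''$.

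\begin{proof}
Restrict the system to the times $t_k=k/L$, and put $\varepsilon=m/L<1$. By sampling successively from conditional distributions, we may assume that $\E[R\mid\cF_{t_k}]$ is a function of the first $k$ increments of $G$ and of a seed $\omega$ independent of $G$. Let
\[
G'=\sqrt{1-\varepsilon}\,G_1+\sqrt\varepsilon\,Z,\qquad R'=\sqrt{1-\varepsilon}\,R,
\]
where the independent vector $Z\sim\N(0,I_m)$ counts as increment number $L+1$.

Let $\mathcal H_k$ be the linear span of the coordinates of the first $k$ increments. For $k\ge1$, let $\mathcal K_k$ be the space of $L^2$ functions of $\omega$ and the first $k-1$ increments, and let $\mathcal K_0=\{0\}$. Since $Q(t_k)-Q(t_{k-1})\preceq\varepsilon I$, admissibility gives
\begin{equation}\label{eq:dist}
\operatorname{dist}\big(\sqrt\alpha\ip a{R'},\mathcal K_k\big)\le\operatorname{dist}\big(\ip a{G'},\mathcal H_k\big),\qquad a\in\R^m,\quad0\le k\le L+1 .
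\end{equation}

Let $\mathsf q_k$ and $\mathsf p_k$ be the projections onto $\mathcal H_{L+1}\ominus\mathcal H_k$ and $\mathcal K_{L+1}\ominus\mathcal K_k$. Starting from $C_{L+1}=0$, we construct contractions $C_k$ between these two spaces such that
\[
C_k\mathsf q_k\ip a{G'}=\sqrt\alpha\,\mathsf p_k\ip a{R'}\ \text{ for all }a,\qquad\mathsf p_{k+1}C_k=C_{k+1}\mathsf q_{k+1}.
\]
The first requirement defines a contraction on a subspace, by \eqref{eq:dist}. It is compatible with the second by the induction hypothesis. So Parrott's theorem provides $C_k$.

We have $\mathsf p_kC_0=C_k\mathsf q_k$, hence $C_0\mathcal H_k\subseteq\mathcal K_k$. Choose an orthonormal basis $g_1,\dots,g_N$ adapted to the flag $(\mathcal H_k)$, and put $f_j=C_0g_j$. Write $G'=Ag$. Then $\sqrt\alpha R'=Af$, $\E ff^\top\preceq I$, and $f_j$ depends only on $(\omega,g_1,\dots,g_{j-1})$. Finally, approximate each $f_j$ in $L^2$ by a smooth compactly supported function, and shrink $f$ slightly to restore $\E ff^\top\preceq I$.
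\end{proof}

Given a triangular pair, draw seeds $\omega_1,\dots,\omega_n$. Also draw a $d\times N$ matrix $(z^1,\dots,z^N)$ with i.i.d.\ rows $\N(0,(I-\E ff^\top)/d)$. For $j=1,\dots,N$, compute
\begin{equation}\label{eq:amp}
\begin{gathered}
f^j_i=f_j(\omega_i,v_i^1,\dots,v_i^{j-1}),\qquad i\le n,\\
w^j=\frac{X^\top f^j}{\sqrt{nd}}-\sqrt\alpha\sum_{l<j}\E[\partial_{g_l}f_j]\,w^l+z^j,\qquad
v^j=Xw^j-\frac{f^j}{\sqrt\alpha}.
\end{gathered}
\end{equation}
This is an AMP iteration with Lipschitz nonlinearities, whose nonlinearity on the $\R^d$ side adds $z^j$. State evolution \cite{JM13,BMN20}, see also \cite[Section 4.1]{MZ24}, says that the empirical law of $(\omega_i,v_i^1,\dots,v_i^N)$ converges in probability to that of $(\omega,v)$. Here $v$ is centered Gaussian and independent of $\omega$, with covariance determined recursively by
\[
\E v_jv_l=\lim\ip{w^j}{w^l}=\E f_j(\omega,v)f_l(\omega,v)+\lim\ip{z^j}{z^l}.
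\]
By induction this covariance is $I_N$. So $W=(w^1,\dots,w^N)A^\top$ realizes the law of $Ag+\alpha^{-1/2}Af$.

Before running \eqref{eq:amp}, project $X$ on the convex set $\{\|X\|_\op\le C\sqrt n\}$ and each $z^j$ on the ball of radius $2$. With high probability this changes nothing. For two inputs $X,X'$, induction shows that $f^j$, $v^j$ and $\sqrt n\,w^j$ have norm $O(\sqrt n)$ and change by $O(|X-X'|)$. Hence $W$ is bounded and $O(n^{-1/2})$-Lipschitz, so it is stable. A diagonal argument shows that $\Fst$ is closed. Lemma \ref{lem:tri} now gives $\Cset\subseteq\Fst$.

\section{Reduction to two stages: Proof that $\cl\Famp=\Cset$}\label{sec:two}

\subsection{Fixed-point paths and incremental stages}

Let $V\sim\N(0,Q)$, and let $f(\omega,V)$ have the same dimension as $V$, with $\E ff^\top\preceq Q$ and square-integrable Jacobian in $V$. For $0\preceq\Pi\preceq Q$, write $V$ as the sum of $V^\Pi\sim\N(0,\Pi)$ and an independent Gaussian vector. Put
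\[
f^\Pi=\E[f\mid\omega,V^\Pi],\quad\Psi(\Pi)=\E f^\Pi(f^\Pi)^\top,\quad D=Q-\Psi(Q),\quad\cL(\Sigma)=\E J_f\Sigma J_f^\top .
\]
The Gaussian Poincar\'e inequality and Jensen's inequality give
\begin{equation}\label{eq:poinc}
0\preceq\Psi(\Pi')-\Psi(\Pi)\preceq\cL(\Pi'-\Pi)\qquad\text{for }\Pi\preceq\Pi' .
\end{equation}
We call $f$ \emph{strictly contracting} if the iterates $\cL^k(I)$ tend to zero exponentially.

\begin{lem}\label{lem:path}
Let $f$ be strictly contracting. For $a,b\in[0,1]$ there is a solution $\Pi(a,b)$ of $\Pi=a\Psi(\Pi)+bD$ which is non-decreasing and Lipschitz in each variable, with $\Pi(0,0)=0$ and $\Pi(1,1)=Q$.
\end{lem}

\begin{proof}
Iterate the monotone map $\Pi\mapsto a\Psi(\Pi)+bD$ from $0$. The iterates increase and stay below $Q$, so they converge to a solution, which is monotone in $(a,b)$. For $a\le a'$ and $b\le b'$, \eqref{eq:poinc} gives $\Pi'-\Pi\preceq\cL(\Pi'-\Pi)+(a'-a+b'-b)Q$. Iterating this inequality gives the Lipschitz bound. In the same way, $Q-\Pi(1,1)\preceq\cL(Q-\Pi(1,1))$ forces $\Pi(1,1)=Q$.
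\end{proof}

This lemma gives the inclusion $\cl\Famp\subseteq\Cset$. Given \eqref{eq:two}, the function $f=(1-\varepsilon)F/\sqrt\alpha$ is strictly contracting, because $\ip S{\cL(\Sigma)}\le(1-\varepsilon)^2\ip S\Sigma$ for $\Sigma\succeq0$. Reveal $V$ along the path $\Pi=\Pi(a,a)$, $a\in[0,1]$. The expected conditional covariance of $f$ is
\[
\Psi(Q)-\Psi(\Pi)=Q-(\Psi(\Pi)+D)\preceq Q-\Pi .
\]
Then continue with $\de G=M\de B$, and set $R=f(V)/\sqrt\alpha+\int M\Phi\,\de B$. This system is admissible. Let $\varepsilon\to0$ and use that $\Cset$ is closed.

For the converse we need to allow extra randomness in the second stage. An \emph{incremental stage} is a pair $(\int\Lambda\,\de B,\int\Xi\,\de B)$ of square-integrable $\R^m$-valued integrals over a bounded interval. Here $B$ is a Brownian motion of any finite dimension, $\Lambda$ is deterministic, $\Xi$ is adapted to $V$, an independent seed and $B$, and $\alpha\E\Xi_t\Xi_t^\top\preceq\Lambda_t\Lambda_t^\top$ for almost every $t$.

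\begin{lem}\label{lem:chatter}
Let $F$ be a $Q$-contraction, and take an incremental stage with $\Sigma=Q+\int\Lambda\Lambda^\top\de t\succ0$. Then the law of $\Sigma^{-1/2}\big(V+F(V)/\alpha+\int(\Lambda+\Xi)\de B\big)$ lies in $\cl\Famp$.
\end{lem}

\begin{proof}
If $O$ is invertible, then $OF(O^{-1}\,\cdot)$ is an $OQO^\top$-contraction. Thus any variable of the form \eqref{eq:two}, with total Gaussian covariance $\Sigma'\succ0$ in place of $I$, has its law in $\Famp$ after multiplication by $(\Sigma')^{-1/2}$. It suffices to approximate by such variables with $\Sigma'\to\Sigma$.

After adding coordinates to $B$ and rotating its increments deterministically, the integral takes the form
\[
\int M(t)\Big(\de B^0+\sum_{l=0}^k\Phi_t^l\,\de B^l\Big),\qquad\sum_l\E\Phi_t^l(\Phi_t^l)^\top\preceq I/\alpha,
\]
with independent $m$-dimensional Brownian motions $B^l$. Approximate $M$ in $L^2$ by a step function. On each interval of a fine partition, replace $\Phi$ by its average over the preceding interval, and by zero on the first. This preserves the bound, by Jensen's inequality. After a further approximation, each value of $\Phi$ is a bounded continuous function of $V$, the seed and finitely many earlier values of $B$, and the bound is strict.

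For $l\ge1$, replace $B^l$ by $\int\epsilon^l(t)\,\de B^0$, where the $\epsilon^l(t)$ are independent random signs, redrawn on each interval of a much finer partition. As its mesh vanishes, the finite-dimensional laws converge to those of independent Brownian motions. The control becomes $\Phi^0_t+\sum_{l\ge1}\epsilon^l(t)\Phi_t^l$. The signs at time $t$ are independent of $\Phi_t$, so its second moment is $\sum_l\E\Phi^l_t(\Phi_t^l)^\top$, which is eventually at most $I/\alpha$. Finally, generate the seed and the signs from an initial segment of $B^0$ on which $M=0$, and rescale time to $[0,1]$.
\end{proof}

\subsection{Proof that $\Cset\subseteq\cl\Famp$}

Fix $P\in\Cset$ and $\varepsilon\in(0,1)$. Consider the cost
\[
\mathcal O=\dBL(\Law(G_1+R),P)+\varepsilon\,\E|R|^2 .
\]
Its infimum $\mathcal O_*$ over admissible systems is at most $\varepsilon m/\alpha$. We show that near-minimizers are close to two-stage laws.

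\medskip\noindent\textbf{Step 1: A new filtration for a triangular pair.}
Use the notation $\Psi,D$ above for the vector $g\sim\N(0,I_N)$. We have $\Psi(\Pi)_{jl}=\E f_j(\omega,g)f_l(\omega,g')$, where $g,g'$ are standard Gaussian with cross-covariance $\Pi$. This entry depends only on the entries $\Pi_{j'l'}$ with $j'<j$ and $l'<l$. So for each $p\in[0,1]$ the equation
\[
\Pi=p\,(\Psi(\Pi)+D),\qquad0\preceq\Pi\preceq I_N,
\]
has a unique solution $\Pi(p)$, reached after $N$ iterations from $0$. It is continuous and non-decreasing, with $\Pi(0)=0$ and $\Pi(1)=I_N$.

Reveal $\omega$ at the start, and reveal $g$ as a Gaussian martingale $g^p$ with covariance $\Pi(p)$. Let $G_p=Ag^p$, $R_p=\E[R\mid\cF_p]$ and $S(p)=A(\Psi(\Pi(p))+D)A^\top$. Then $S$ is non-decreasing, and
\begin{equation}\label{eq:S}
S(1)=I,\qquad Q(p):=\Cov(G_p)=pS(p),\qquad S(p)-\alpha\E R_pR_p^\top=ADA^\top\succeq0 .
\end{equation}
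In particular $\alpha\E\Cov(R\mid\cF_p)=I-S(p)$, so this system is admissible.

For $p_0\le p<p'$ we have $p_0(S(p')-S(p))\preceq Q(p')-Q(p)$. Parametrize time by $\Tr\Pi$, which makes $\Pi$ Lipschitz, and apply It\^o's formula. We find that
\begin{equation}\label{eq:tail}
\big(G_1-G_{p_0},\ \sqrt{p_0}\,(R-R_{p_0})\big)
\end{equation}
is an incremental stage with initial data $(\omega,g^{p_0})$.

By Lemma \ref{lem:tri}, there are such systems, indexed by $j$, with $\mathcal O\to\mathcal O_*$. By Helly's theorem, we may assume that $S_j\to S$ pointwise. Fix $p_0\in(1-\varepsilon,1)$ at which $S$ is differentiable. Let $(V_j,Y_j)$ be the value of $(G_{p_0},R_{p_0})$ in system $j$, and pass to a limit $(V,Y)$ in law. Then $V\sim\N(0,Q)$ with $Q=p_0S(p_0)$, and $\alpha\E YY^\top\preceq S(p_0)$. So both vectors lie in the range $E$ of $Q$.

\medskip\noindent\textbf{Step 2: $Y$ is a function of $V$.}
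Let $(V',U')$ be any coupling of $\Law(V_j)$ and $\Law(V_j+Y_j)$, and put
\[
Z=\E(U'-V')(U'-V')^\top-\E Y_jY_j^\top,\qquad\lambda=\max(0,\lambda_{\max}(Z)).
\]
We build a competitor to system $j$. Run a Gaussian martingale with the same path up to $p_0$, and call its endpoint $V'$. Sample $U'$ from the coupling. Then sample $(\omega,g^{p_0})$ from its conditional law given $V_j+Y_j=U'$, and continue with the increments of system $j$. The competitor has reaction $(U'-V')+(R-R_{p_0})$. It has the same terminal law as system $j$, and the same expected conditional covariances for $p\ge p_0$. Its matrix $\E RR^\top$ differs by $Z$.

Toss a coin at time zero, and use system $j$ with probability $p_0$ and the competitor otherwise. For $p<p_0$, the mixture satisfies
\[
\alpha\E\Cov(R\mid\cF_p)\preceq p_0(I-S_j(p))+(1-p_0)(I+\alpha Z)\preceq(1+\alpha\lambda)(I-Q_j(p)).
\]
Here we used $p_0S_j(p)\succeq Q_j(p)$ and $I-Q_j(p)\succeq(1-p_0)I$. Also $\alpha\E RR^\top\preceq(1+\alpha\lambda)I$. So the mixture becomes admissible when its reaction is divided by $\sqrt{1+\alpha\lambda}$, which moves the terminal law by at most $C\lambda$. Comparing its cost with $\mathcal O_*$ gives
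\[
\varepsilon(1-p_0)\Tr Z+C\lambda\ge-o(1)\qquad\text{as }j\to\infty,
\]
uniformly over couplings.

The possible matrices $Z$ form a bounded convex set, and $\lambda=\max\{\ip\Theta Z:\Theta\succeq0,\ \Tr\Theta\le1\}$. By the minimax theorem, there are bounded matrices $\Theta_j\succeq\varepsilon(1-p_0)I$ with $\ip{\Theta_j}Z\ge-o(1)$ for all couplings. Equivalently, $(V_j,V_j+Y_j)$ maximizes $\E\ip{V'}{\Theta_jU'}$ up to $o(1)$.

Pass to a limit $\Theta\succ0$. Every coupling of the limiting marginals is a limit of couplings of the $j$-th marginals. The products $\ip{V'}{\Theta_jU'}$ are uniformly integrable, because $V'$ is Gaussian and $U'$ is bounded in $L^2$. Hence $(V,V+Y)$ is an optimal coupling on $E$ for the cost $\ip{u-v}{\Theta(u-v)}$. Brenier's theorem \cite{Bre91} says that an optimal coupling for a quadratic cost is induced by a map when the first marginal has a density. Since $V$ has a density on $E$, we get $Y=F_0(V)$.

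\medskip\noindent\textbf{Step 3: The map is contracting.}
Fix $p<p_0$, and take a joint limit of $(G_p,R_p,V_j,Y_j)$. In this limit, $V-G_p$ is independent of $(G_p,R_p)$. So $\E[F_0(V)\mid G_p,R_p]=\E[F_0(V)\mid G_p]$. Together with \eqref{eq:S} and Fatou's lemma, this gives
\[
\alpha\,\E\Cov(F_0(V)\mid G_p)\preceq S(p_0)-S(p).
\]
Let $f$ be a Hermite truncation of $\sqrt{\alpha p_0}\,F_0$ on $E$, with $L^2$ error at most $\varepsilon$. Extend it to $\R^m$ by composing with the projection onto $E$. Distinct chaoses remain orthogonal after conditioning on $G_p$, so truncation preserves our inequalities. With $\Psi$ and $\cL$ now referring to $f$,
\[
\E ff^\top\preceq Q,\qquad\Psi(Q)-\Psi(pS(p))\preceq p_0(S(p_0)-S(p)).
\]
Divide by $p_0-p$ and let $p\uparrow p_0$. The derivative of $\Psi$ at $Q$ is $\cL$. With $\dot Q=S(p_0)+p_0S'(p_0)$, we obtain
\[
\cL(\dot Q)\preceq\dot Q-S(p_0).
\]
Both $\dot Q$ and $S(p_0)$ vanish on $E^\perp$ and are positive definite on $E$. So $\cL(\dot Q)\preceq(1-c_0)\dot Q$ for some $c_0>0$. Since $J_f$ vanishes on $E^\perp$, the map $f$ is strictly contracting.

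\medskip\noindent\textbf{Step 4: Combining the stages.}
Apply Lemma \ref{lem:path} to $f$. Let $Q_*=\Pi(1,0)$ and $F_*=\sqrt\alpha\,f^{Q_*}$, viewed as a polynomial in $V^{Q_*}$. Then $\E F_*F_*^\top=\alpha Q_*$. The matrix $S_*=\sum_{k\ge0}(\cL^*)^k(I)$ is positive definite and satisfies $\E J_f^\top S_*J_f\preceq S_*$. By Jensen's inequality, $F_*$ is a $Q_*$-contraction.

Reveal the rest of $V$ along the Lipschitz path $\Pi(1,b)$, $b\in[0,1]$. On this path $\de\Psi(\Pi)=\de\Pi-D\,\de b\preceq\de\Pi$. So the increments of $(V^\Pi,f^\Pi/\sqrt\alpha)$ form an incremental stage, at the end of which the total is $V+f(V)/\sqrt\alpha$.

Use the seed to sample the initial data of \eqref{eq:tail} for system $j$, coupled with $V$ so that $(V_j,Y_j)-(V,F_0(V))\to0$ in probability. Then append the stage \eqref{eq:tail}. The total Gaussian covariance is $Q+I-Q_j(p_0)$, which tends to $I$. The output differs from the terminal variable $G_1+R$ of system $j$ by
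\[
(V-V_j)+\big(f(V)/\sqrt\alpha-\sqrt{p_0}\,Y_j\big)-(1-\sqrt{p_0})R .
\]
Lemma \ref{lem:chatter} and $\mathcal O_*\le\varepsilon m/\alpha$ now give $\dBL(P,\Famp)\le C\varepsilon$. Since $\varepsilon$ is arbitrary, Theorem \ref{thm:main} is proved. \qed

\section{Duality and the Parisi formula: Proof of Theorem \ref{thm:parisi}}\label{sec:parisi}

Let $v(Q)$ be the supremum of $\E h(G_1+R)$ over admissible systems with path $Q$. By Theorem \ref{thm:main}, $\Val_{m,\alpha}(h)=\sup_Qv(Q)$. We show that $v(Q)=\inf\mathsf P_Q$.

\medskip\noindent\textbf{The Lagrangian.}
Fix a grid, and consider arbitrary systems on it. Let $\Delta R_0=\E[R\mid\cF_0]$, and let $\Delta R_k$, $k\ge1$, be the later martingale increments. Attach a multiplier $\frac12\Theta_{-1}\succeq0$ to the constraint $\E RR^\top\preceq I/\alpha$. For $0\le k<L$, attach $\frac12\Theta_k\succeq0$ to $\E\Cov(R\mid\cF_{t_k})\preceq(I-Q(t_k))/\alpha$. With $\Gamma_k=\Theta_{-1}+\dots+\Theta_{k-1}$, the dual function is
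\[
\mathsf D(\Theta)=\sup\E\Big[h(G_1+R)-\frac12\sum_{k=0}^L\ip{\Delta R_k}{\Gamma_k\Delta R_k}\Big]+\frac1{2\alpha}\sum_{k=1}^L\Tr(\Gamma_k\Delta Q_k).
\]
Adding $\varepsilon I$ to $\Theta_{-1}$ increases $\mathsf D$ by at most $\varepsilon m/(2\alpha)$, so we may assume $\Theta_{-1}\succ0$. The relations $\Gamma_k^{-1}=A_k+\dots+A_L$ then put the multipliers in bijection with the matrices $A$ of the theorem.

We claim that $\mathsf D(\Theta)=\mathsf P_Q(t,A)$. Given $R$, the martingale $Z_k=\sum_{l\le k}\Gamma_l\Delta R_l$ satisfies $\sum_kA_kZ_k=R$. For any adapted square-integrable $(z_k)$ with $\sum_kA_kz_k=R$,
\[
\sum_k\E\ip{Z_k}{A_kz_k}=\E\ip{Z_L}R=\sum_k\E\ip{\Delta R_k}{\Gamma_k\Delta R_k}.
\]
By Cauchy--Schwarz, the right side is the minimum of $\sum_k\E\ip{z_k}{A_kz_k}$ over such $z$, attained at $z=Z$. So the supremum in $\mathsf D$ equals
\[
\sup_{z\text{ adapted}}\E\Big[h\Big(G_1+\sum_kA_kz_k\Big)-\frac12\sum_k\ip{z_k}{A_kz_k}\Big].
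\]
By backward induction this is $f_0(0)$, which proves the claim.

\medskip\noindent\textbf{No duality gap.}
Weak duality gives $v(Q)\le\inf\mathsf P_Q$. Conversely, let $v_\varepsilon$ be the supremum of $\E h(G_1+R)$ over $\varepsilon$-admissible systems on a grid of mesh at most $\varepsilon$.

The objective and the finitely many constraint matrices are affine under mixing of systems by an $\cF_0$-measurable coin. So their possible values form a convex subset of a finite-dimensional space. The choice $R=0$ is strictly feasible. Lagrange duality under Slater's condition yields
\[
v_\varepsilon=\inf_\Theta\Big\{\mathsf D(\Theta)+\frac\varepsilon{2\alpha}\sum_k\Tr\Theta_k\Big\}\ge\inf\mathsf P_Q .
\]
Lemma \ref{lem:compact} gives $\limsup_{\varepsilon\to0}v_\varepsilon\le v(Q)$. The first formula follows.

\medskip\noindent\textbf{The case $m=1$.}
Now $Q(t)=t$. Suppose that $\mu=\mu_k\ge0$ on $[t_{k-1},t_k)$, and put $\delta_k=t_k-t_{k-1}$. Then
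\[
f_\mu(t_{k-1},x)=\frac1{\mu_k}\log\E e^{\mu_kf_\mu(t_k,\,x+g_k)}\ge\mathsf H_{\mu_k\delta_k}\big(\E f_\mu(t_k,\cdot+g_k)\big)(x),
\]
where the middle term is a plain expectation if $\mu_k=0$. The inequality is the Gibbs variational principle, restricted to translates of the law of $g_k$. With $A_{k-1}=\mu_k\delta_k$ and $A_L=c$, we get $f_\mu(0,0)\ge f_0(0)$. The second term of $\mathsf P_Q$ is then a Riemann sum for the second term of $\mathsf F$. Refining the grid gives $\mathsf F(\mu,c)\ge\inf\mathsf P_Q$.

Conversely, given $(t,A)$, take $c=A_L$. Let $\mu_\varepsilon=A_k/\varepsilon$ on $[t_k,t_k+\varepsilon)$ for $k<L$, and $\mu_\varepsilon=0$ elsewhere. The function $\mathsf H_ch$ is bounded and Lipschitz, and every step of either recursion preserves these bounds. For $A>0$ and $g\sim\N(0,1)$, Laplace's method gives
\[
\frac\varepsilon A\log\E\exp\Big(\frac A\varepsilon f(x+\sqrt\varepsilon g)\Big)\to\mathsf H_Af(x)\qquad\text{as }\varepsilon\to0,
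\]
uniformly over $x$ and over $f$ obeying those bounds. Hence $f_{\mu_\varepsilon}(0,0)\to f_0(0)$. The second term converges by dominated convergence, so $\mathsf F(\mu_\varepsilon,c)\to\mathsf P_Q(t,A)$. \qed

\appendix
\section{Proof of Theorem \ref{thm:degree}}

\textbf{Degree $o(n)$.} These polynomials are stable, so they realize only laws in $\Cset$. Conversely, the algorithm of Section \ref{sec:amp} is $O(n^{-1/2})$-Lipschitz with values in $\R^{d\times m}$, so $\E|\nabla_XW|^2=O(1)$. Its Hermite truncation at degree $D_n$ therefore has squared $L^2$ error $O(1/D_n)\to0$. Lemma \ref{lem:tri} and a diagonal argument give all of $\Cset$.

\medskip\noindent\textbf{Degree $\omega(n)$.} Every realized law is feasible, by orthonormalizing the output. Conversely, let $P\in\Fall$, and choose $\beta_n\to\infty$ with $\beta_n^2n/D_n\to0$. On orthonormal frames, consider the density with respect to the uniform measure
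\[
q_X(W)\propto\exp\big(-\beta_nn\,\dBL(\widehat P(X,W),P)\big).
\]
The minimum of the distance in the exponent tends to zero in probability. This distance is $C$-Lipschitz in $W$ when $\|X\|_\op\le C\sqrt n$. Balls of radius $r$ have uniform measure at least $e^{-C_rn}$. Since $\beta_n\to\infty$, a sample from $q_X$ realizes $P$.

The same distance is $n^{-1/2}$-Lipschitz in $X$. So $|\nabla_X\log q_X|\le2\beta_n\sqrt n$, and $\int|\nabla_X\sqrt{q_X}|^2\de W\le\beta_n^2n$. Let $X'$ be an $e^{-1/D_n}$-correlated copy of $X$. The Hermite expansion gives
\[
\E\int\big(\sqrt{q_X}-\sqrt{q_{X'}}\big)^2\de W\le2\beta_n^2n/D_n\to0 .
\]

Now use correlated sampling \cite{Hol09}. The seed is an i.i.d.\ sequence $(W_j,u_j)$ of uniform frames and uniform numbers in $[0,1]$. The output $W(X)$ is the first $W_j$ with $u_j\le e^{-2\beta_nn}q_X(W_j)$. It has law $q_X$, and $W(X)\ne W(X')$ with conditional probability at most $\int|q_X-q_{X'}|\,\de W$. Thus $\E|W(X)-W(X')|^2\to0$. This quantity is at least $2(1-e^{-1})$ times the squared $L^2$ norm of the part of $W$ of degree above $D_n$. So the truncation of $W$ at degree $D_n$ realizes $P$, and its second moment is at most $m$. \qed

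\begin{thebibliography}{FJSW26}\small
\bibitem[AMS21]{AMS21} A. El Alaoui, A. Montanari, M. Sellke. Optimization of mean-field spin glasses. \emph{Ann. Probab.} 49, 2021.
\bibitem[BE02]{BE02} O. Bousquet, A. Elisseeff. Stability and generalization. \emph{J. Mach. Learn. Res.} 2, 2002.
\bibitem[BKN18]{BKN18} P. Bickel, G. Kur, B. Nadler. Projection pursuit in high dimensions. \emph{Proc. Natl. Acad. Sci.} 115, 2018.
\bibitem[BMN20]{BMN20} R. Berthier, A. Montanari, P.-M. Nguyen. State evolution for approximate message passing with non-separable functions. \emph{Inf. Inference} 9, 2020.
\bibitem[Bre91]{Bre91} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44, 1991.
\bibitem[CM26]{CM26} H.-B. Chen, J.-C. Mourrat. On Hamilton--Jacobi equations and perceptron models. arXiv:2611.20870.
\bibitem[DF84]{DF84} P. Diaconis, D. Freedman. Asymptotics of graphical projection pursuit. \emph{Ann. Statist.} 12, 1984.
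\bibitem[Eld20]{Eld20} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem[FJSW26]{FJSW26} D. Fu, C. Jones, Y. Sohn, A. S. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830.
\bibitem[Hol09]{Hol09} T. Holenstein. Parallel repetition: simplification and the no-signaling case. \emph{Theory Comput.} 5, 2009.
\bibitem[HS21]{HS21} B. Huang, M. Sellke. Tight Lipschitz hardness for optimizing mean field spin glasses. arXiv:2110.07847.
\bibitem[HS23]{HS23} B. Huang, M. Sellke. Algorithmic threshold for multi-species spherical spin glasses. Preprint, 2023.
\bibitem[HS25]{HS25} B. Huang, M. Sellke. Strong low degree hardness for stable local optima in spin glasses. Preprint, 2025.
\bibitem[HSS26]{HSS26} B. Huang, M. Sellke, N. Sun. Algorithmic threshold for high-dimensional projection pursuit I: general theory. arXiv:2608.29416.
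\bibitem[JM13]{JM13} A. Javanmard, A. Montanari. State evolution for general approximate message passing algorithms, with applications to spatial coupling. \emph{Inf. Inference} 2, 2013.
\bibitem[KMT93]{KMT93} E. Katsoulis, R. Moore, T. Trent. Interpolation in nest algebras and applications to operator corona theorems. \emph{J. Operator Theory} 29, 1993.
\bibitem[Li26]{Li26} Z. Li. Almost sharp equivalence between approximate message passing and low-degree polynomials. arXiv:2609.06988.
\bibitem[Mon08]{Mon08} A. Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19, 2008.
\bibitem[MW22]{MW22} A. Montanari, A. S. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. Preprint, 2022.
\bibitem[MZ22]{MZ22} A. Montanari, K. Zhou. Overparametrized linear dimensionality reductions: from projection pursuit to two-layer neural networks. Preprint, 2022.
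\bibitem[MZ24]{MZ24} A. Montanari, K. Zhou. Which exceptional low-dimensional projections of a Gaussian point cloud can be found in polynomial time? arXiv:2406.02970.
\bibitem[MZ26]{MZ26} A. Montanari, K. Zhou. Replica symmetry breaking and algorithmic thresholds in empirical risk minimization under multi-index model. arXiv:2606.28573.
\bibitem[Ope26]{Ope26} OpenAI. The free energy of the spherical random perceptron. Preprint, September 2026.
\bibitem[Par78]{Par78} S. Parrott. On a quotient norm and the Sz.-Nagy--Foia\c{s} lifting theorem. \emph{J. Funct. Anal.} 30, 1978.
\bibitem[Sel21]{Sel21} M. Sellke. Optimizing mean field spin glasses with external field. arXiv:2105.03506.
\end{thebibliography}

\end{document}
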